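# Formal rigidity of singular holomorphic foliations of codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let ω define a germ of codimension one holomorphic foliation on (ℂⁿ,0), with arbitrary singularities. We prove that every germ formally equivalent to it is analytically equivalent to it, unless ω/√R is closed for some formal series R ≠ 0. Dicritical plane foliations are rigid without exception. Under the same hypotheses, every formal conjugacy between plane vector fields converges, and the formal and analytic groups of transverse symmetries studied by Cerveau and Lins Neto coincide.

## 1. Introduction

A germ of codimension one foliation 𝓕 on (ℂⁿ,0), n ≥ 2, is given by a holomorphic 1-form ω with ω∧dω = 0 whose coefficients have no common factor. We always assume ω(0) = 0. A *formal equivalence* from 𝓕 to a foliation 𝓖 given by ω′ is a formal diffeomorphism φ with φ\*ω′ = uω, where u is a unit. The germ 𝓕 is *rigid* if every germ formally equivalent to it is analytically equivalent to it.

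### Previous results

Saddle-nodes and resonant saddles have infinite-dimensional analytic moduli within a formal class [MR1, MR2]. More degenerate singularities have repeatedly turned out to be rigid.

- Cerveau and Moussu [CMo] proved rigidity for most non-abelian subgroups of Diff(ℂ,0), and applied it to cuspidal singularities.
- Le Floch [LF] and Voronin [V] proved rigidity of plane germs under genericity assumptions.
- Ortiz-Bobadilla, Rosales-González and Voronin [ORV] treated generic dicritical foliations and vector fields in the plane. See also [Ca].
- Fernández-Sánchez and Mozo-Fernández [FM] recently proved rigidity for one family of nilpotent singularities with a tangent saddle-node.

For n ≥ 3, the results I know concern special families, such as the cuspidal foliations of [FMN].

Cerveau and Lins Neto [CL] studied the group Iso(𝓕)/Fix(𝓕) of symmetries modulo those fixing every leaf. They showed that its formal counterpart is a torsion group when 𝓕 has no formal integrating factor. They proved it finite when n = 2 and some component of the exceptional divisor has non-abelian holonomy. They asked when the analytic and formal groups coincide (Problem 1), and whether torsion implies finiteness (Problem 2).

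### New results

A *formal integrating factor* is a formal series f ≠ 0 with d(ω/f) = 0. We call 𝓕 **exceptional** if there is a formal series R ≠ 0 with

$$dR\wedge\omega=2R\,d\omega,\tag{1}$$

that is, with ω/√R closed. An integrating factor f gives the solution R = f².

A *section* is a smooth surface germ S through 0 such that ω|_S has an isolated zero. Sections always exist (Lemma 5.1). A plane foliation is *dicritical* if some component of the exceptional divisor of its reduction is not invariant. It has a *tangent saddle-node* if that divisor contains the weak separatrix of a saddle-node. Neither property depends on the chosen reduction.

**Theorem A.** *Let φ be a formal equivalence from 𝓕 to 𝓖 on (ℂⁿ,0). Assume one of the following:*

- *(a) 𝓕 is not exceptional;*
- *(b) the restriction of 𝓕 to some section is dicritical or has a tangent saddle-node;*
- *(c) φ converges on some smooth analytic curve γ through 0 with ω|_γ ≢ 0.*

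*Then for every N there is an analytic equivalence from 𝓕 to 𝓖 with the same N-jet as φ.*

There is no genericity assumption and no restriction on the dimension or the singular set. Part (c) gives a necessary and sufficient criterion for all foliations: two germs are analytically equivalent if and only if some formal equivalence converges on one smooth non-invariant curve. The square root in (1) cannot be avoided (§8).

The map φ itself need not converge, since one can move along leaves for a divergent time. For vector fields the conclusion is stronger.

**Theorem B.** *Let Z be a holomorphic vector field on (ℂ²,0) with an isolated zero, whose foliation satisfies (a) or (b). Then every formal conjugacy from Z to a holomorphic vector field converges.*

Let Iso(𝓕) and $\widehat{\rm Iso}(\mathcal F)$ be the groups of analytic and formal self-equivalences. We make the definition of Fix in [CL] precise as follows. A germ Φ ∈ Iso(𝓕) belongs to Fix(𝓕) if, for each neighbourhood U of 0, the points z and Φ(z) lie on the same leaf of 𝓕|_U for all regular z close enough to 0. Let $\widehat{\rm Fix}(\mathcal F)$ be the closure of Fix(𝓕) in the Krull topology.

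**Theorem C.** *If 𝓕 satisfies (a) or (b), the natural map*

$$\mathrm{Iso}(\mathcal F)/\mathrm{Fix}(\mathcal F)\longrightarrow\widehat{\rm Iso}(\mathcal F)/\widehat{\rm Fix}(\mathcal F)$$

*is an isomorphism. Under (a), both groups are finite.*

This settles both problems of [CL] for all non-exceptional foliations of codimension one. We do not classify the exceptional foliations that fail (b); some are rigid and some are not.

### Method

In the plane, convergence of the transverse part of φ at one point of the reduction suffices (§3). If it diverges everywhere, we construct a solution of (1) (§4). In higher dimension we use no reduction of singularities. Instead we express the obstruction to extending an equivalence from a section as analytic equations in finitely many variables, and apply Artin's theorem (§5).

Several ideas come from earlier work: the use of the maximum principle [MM], cocycles of tangent flows [M, MS], transport of transverse structures across corners [P], and extension from plane sections [MM, CMa].

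## 2. Tools

We write 𝔪 for the maximal ideal of the power series ring at hand. We use faithful flatness of completion freely. In particular, a formal series that is a quotient of convergent series converges. We also use the following standard results.

**(T1) Artin's theorem** [A]. A formal solution ĉ(t), with ĉ(0) = 0, of convergent equations F_j(t,c) = 0 can be approximated to any order by convergent solutions. By Noetherianity, there may be infinitely many equations.

**(T2) Reduced plane singularities** [MM, MR1, IY]. Each has a formal integrating factor. Call such a singularity *integrable* if it has a first integral xᵃyᵇ in holomorphic coordinates, with a, b positive and coprime. The holonomy of a separatrix with nonzero eigenvalue has finite order exactly when the singularity is integrable. A saddle-node has no nonconstant formal meromorphic first integral. If its weak separatrix converges, it is generated in holomorphic coordinates by xᵏ∂ₓ + y·(unit)·∂_y, with k ≥ 2.

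**(T3) Blow-ups.** Let π: (M,E) → (ℂ²,0) be a composition of point blow-ups. Let 𝒪 be the sheaf of holomorphic germs at points of E, and $\hat{\mathcal O}$ its completion along E. Then H⁰(E,𝒪) = ℂ{z}, H¹(E,𝒪) = 0 and $H^0(E,\hat{\mathcal O})=\mathbb C[[z]]$.

**(T4) Summability** [LR]. Suppose a series is the asymptotic expansion of holomorphic functions on sectors of opening greater than π/k covering a punctured disc, and consecutive differences are exponentially small of order k. Then it is k-summable and these functions are its sums (Ramis–Sibuya). A series converges if it is k-summable with no singular direction, or if it is k-summable for two values of k (Ramis).

### Slides

Let ω and ω′ define foliations on (ℂⁿ,0) and (ℂᵐ,0). A *solution* is a formal map φ: (ℂⁿ,0) → (ℂᵐ,0) with φ\*ω′ = (unit)·ω. It is *approximable* if it is a Krull limit of convergent solutions.

Let ξ be a holomorphic vector field with ξ(0) = 0 and ω′(ξ) = 0. For a formal function τ ∈ 𝔪, the *slide* of φ along ξ for time τ is

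$$(\tau*\varphi)(z)=\mathrm{Fl}_\xi^{\tau(z)}(\varphi(z)),$$

where Fl denotes the flow. The pull-back of ω′ by (t,z) ↦ Flᵗ(z) is a unit times ω′, so slides of solutions are solutions. Slides do not change linear parts. Along a fixed ξ they are additive:

$$\sigma*(\tau*\varphi)=(\sigma+\tau)*\varphi.$$

**Lemma 2.1.** *If φ′ is a Krull limit of iterated slides of φ, then φ is approximable if and only if φ′ is.*

*Proof.* A slide is an isometry of the set of solutions for the Krull metric. Truncating τ shows that it maps the closed set of approximable solutions onto itself. So φ and φ′ have the same distance from that set. ∎

## 3. The plane: from transverse convergence to convergence

Let n = 2, ω′ = a₁dz₁ + a₂dz₂ and X = a₂∂₁ − a₁∂₂. All slides are along X. This section and the next prove the following.

**Theorem 3.1.** *Under (a), (b) or (c), some slide τ∗φ converges.*

### Setting

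By Seidenberg's theorem, choose a nontrivial composition of blow-ups π: (M,E) → (ℂ²,0) such that the transform of 𝓖 has these properties:

- All singularities are reduced.
- The dicritical components are pairwise disjoint, free of singular points and transverse to the foliation.
- Every tangent saddle-node is a corner of E. One further blow-up of such a point achieves this.
- In case (c), the strict transform of φ(γ) meets E at a regular point. This is possible because the order of a local generating form on that parametrized curve drops at each blow-up of a singular point on it.

The words *regular* and *singular* always refer to the foliation. Only singular points and points of dicritical components need be blown up. By induction these are zeros of the lift of X. So X lifts to a holomorphic field tangent to E, with no zeros off E.

Let 𝓘 be the ideal of E. Where E = {y = 0}, a germ of $\hat{\mathcal O}$ is a series Σ c_j(x)yʲ whose coefficients are holomorphic on a common disc. At a corner, it is a series with this property along both branches.

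Change the source coordinates by a high truncation of φ. Then φ lifts to an automorphism Φ of the completion of M along E, with Φ ≡ id mod 𝓘ᴺ. Here N is as large as we wish, while π and X stay fixed. Thus π also reduces 𝓕, with the same singular points and invariant components. We slide Φ locally, for times in $\mathcal I\hat{\mathcal O}$.

Call local coordinates (x,y) at p ∈ E *adapted* if E ⊂ {xy = 0} and X(x) = μ·(unit), where μ is a monomial vanishing only on E. At a regular point, take flow-box coordinates in which 𝓖 is dy = 0. At a singular corner adapted coordinates exist by (T2), with either branch as {y = 0}. Take N larger than the finitely many exponents occurring in these monomials.

**Lemma 3.2.** *In adapted coordinates, some local slide of Φ has first component x. Moreover, if two local slides Ψ and τ∗Ψ of Φ both converge, then τ converges.*

*Proof.* The flow preserves each branch of E, so X(x)∘Flᵗ = μ·(unit). Integrating in t gives x∘Flᵗ − x = μ·t·U(t,·), with U a unit. Hence

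$$x\circ(\tau*\Psi)-x\circ\Psi=(\mu\circ\Psi)\,\tau\,U(\tau,\Psi).\tag{2}$$

Now μ∘Ψ is a unit times μ, and x − x∘Φ lies in $\mu\mathcal I\hat{\mathcal O}$. Both claims follow by solving (2) for τ with the implicit function theorem. ∎

Call p ∈ E *tame* if some local slide of Φ converges at p. This is an open condition.

At a regular point p, let f and g be submersive first integrals of 𝓕 and 𝓖 vanishing at p. Then

$$g\circ\Phi=\theta_p\circ f$$

for a formal diffeomorphism θ_p in one variable, and slides do not change it. By Lemma 3.2, *p is tame if and only if θ_p converges.*

For an invariant component D, let D° be D minus the singular points. The identity above holds throughout a flow box. Since D° is connected, either all its points are tame or none is.

### Crossing singular points

**Lemma 3.3.** *If D° is tame, so is every singular point p ∈ D.*

*Proof.* Take coordinates at p with D = {y = 0}, adapted if p is a corner. Fix a small circle |x| = r. Near its points g∘Φ converges and ∂g/∂y ≠ 0. So the conditions

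$$g\bigl(x',H(x,y,x')\bigr)=(g\circ\Phi)(x,y),\qquad H(x,0,x')=0$$

define a holomorphic function H. It does not depend on the choice of g, so it is defined near the whole set {|x| = r, y = 0, x′ = x}. Every slide Ψ = (Ψ₁,Ψ₂) of Φ satisfies Ψ₂ = H(x,y,Ψ₁) along the circle.

Suppose p is a corner. By Lemma 3.2 arrange Ψ₁ = x. Then Ψ₂ = Σψ_j(x)yʲ converges near the circle, so |ψ_j| ≤ Cʲ⁺¹ there. By the maximum principle this holds on the disc, and Ψ converges.

Suppose p is not a corner. Write X = y^ν(A∂ₓ + B∂_y), with A and B coprime and A(x,0) = xᵏ·(unit). For j ≥ N > ν, a slide for time $s(x)y^{j-\nu}$ changes the first component by s(x)A(x,0)yʲ + O(yʲ⁺¹), and the second by O(yʲ⁺¹). Dividing by xᵏ at each order, we obtain a slide Ψ with

$$\Psi_1=x+\sum_{i<k}\hat c_i(y)x^i,\qquad \hat c_i\in y^N\mathbb C[[y]].$$

Expand in a Laurent series:

$$H\Bigl(x,y,x+\sum_{i<k}c_ix^i\Bigr)=\sum_{j\in\mathbb Z}H_j(y,c)x^j.$$

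The coefficients of Ψ₂ are holomorphic on the disc, so H_j(y,ĉ(y)) = 0 for all j < 0. By (T1), these equations have a convergent solution c(y) ≡ ĉ(y) mod yᴸ, for any L. Put Ψ′₁ = x + Σc_i(y)xⁱ and Ψ′₂ = H(x,y,Ψ′₁). The map Ψ′ extends holomorphically over the disc. We claim that Ψ′ = Ψ when L is large.

If not, let ℓ ≥ L be the order of c − ĉ. Then $\Psi'-\Psi=y^\ell(\delta_1,\delta_2)$, where δ₁(x,0) is a nonzero polynomial of degree less than k. Put Ã = A∘Ψ and B̃ = B∘Ψ. Along the circle g∘Ψ′ = g∘Ψ, and dg is a unit times A dy − B dx. Taylor's formula gives

$$\delta_2\tilde A-\delta_1\tilde B\equiv0\pmod{y^\ell}$$

along the circle, hence on the disc.

The series Ã and B̃ are coprime in ℂ[[x,y]], so yᵉ ∈ (Ã,B̃) for some e independent of L. If L > e, then δ₂Ã − δ₁B̃ = y(αÃ + βB̃) for some α, β. Thus Ã divides δ₁ + yβ. Setting y = 0 shows that xᵏ divides δ₁(x,0), a contradiction. ∎

**Proposition 3.4.** *If one θ_p converges, then some slide τ∗φ converges.*

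*Proof.* On a dicritical component {x = 0}, the map Φ is the identity. So g(0,y) = θ_p(f(0,y)), and every θ_p there converges. Together with Lemma 3.3 and the connectedness of E, this shows that every point of E is tame.

Cover E by finitely many open sets U_i with times τ_i for which τ_i∗Φ converges. Arrange that no overlap contains a singular point. By Lemma 3.2 the differences τ_i − τ_j converge. By (T3), τ_i − τ_j = σ_i − σ_j with σ_i ∈ 𝒪(U_i). The restrictions σ_i|_E glue to a constant, which we subtract.

The series τ_i − σ_i now glue to a global section of $\mathcal I\hat{\mathcal O}$, that is, to a formal series τ ∈ 𝔪. On U_i we have τ∗Φ = (−σ_i)∗(τ_i∗Φ), which converges. By (T3), τ∗φ converges. ∎

### Cases (b) and (c)

The dicritical case is contained in the proof above. In case (c), let γ̃ be the lift of a parametrization of γ, and let p = γ̃(0). Then θ_p∘f∘γ̃ = g∘Φ∘γ̃ converges. Since f∘γ̃ is convergent and nonconstant, θ_p converges. The next lemma completes case (b).

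**Lemma 3.5.** *If D contains the weak separatrix of a saddle-node, then D° is tame.*

*Proof.* The saddle-node is a corner. By (T2) and Lemma 3.2, we may assume that 𝓖 is xᵏdy = y b̃(x,y)dx and that a slide of Φ has the form (x,ψ), with ψ = Σ_{j≥1}ψ_j(x)yʲ. Then 𝓕 is xᵏdy = y b(x,y)dx, with b convergent and b(0) = b̃(0) =: b₀ ≠ 0.

Choose a small x₀ with x₀ᵏ⁻¹/b₀ real and positive. The solution of ẋ = −xᵏ/b₀ starting at x₀ tends to 0 along a ray as t → +∞. Above this path, the leaves of 𝓕 solve ẏ = −y b(x(t),y)/b₀. So the transport maps P_t are defined on a fixed disc, and $|P_t(y)|\le e^{-t/2}|y|$. It follows that

$$\frac{P_t(y)}{P_t'(0)}=y\exp\Bigl(-\frac1{b_0}\int_0^t\bigl[b(x(s),P_s(y))-b(x(s),0)\bigr]ds\Bigr)$$

converges uniformly to a holomorphic coordinate K(y). Likewise, the transport maps Q_t of 𝓖 give a holomorphic coordinate K̃.

As formal series in y,

$$\psi(x(t),P_t(y))=Q_t(\psi(x_0,y)).$$

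Divide by Q′_t(0) = ψ₁(x(t))P′_t(0)/ψ₁(x₀), and let t → ∞ in each coefficient. Each ψ_j is bounded, ψ₁(0) ≠ 0 and P′_t(0) → 0. We obtain ψ₁(x₀)K(y) = K̃(ψ(x₀,y)). Hence ψ(x₀,·) converges. ∎

## 4. The plane: divergence forces integrability

In this section E has no dicritical component and no tangent saddle-node.

We consider two equivalence relations on nonzero series in zℂ[[z]]. The second is needed only for Theorem B.

- **(M)** α ≈ β if both are convergent functions of one formal coordinate.
- **(A)** α ≈ β if α − β converges.

Relation (M) is transitive because that coordinate is determined, up to a convergent change, as $\alpha^{1/\operatorname{ord}\alpha}$. Both relations, and divergence, are preserved by precomposition with a nonconstant convergent germ.

A *polar differential* is a formal quadratic differential (dz/z)²/r(z), with 0 ≠ r ∈ ℂ[[z]]. If a polar differential is invariant under the deck group of a ramified cover ρ, it is the pull-back of a unique polar differential. To see this, write ρ = zᵈ.

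**Lemma 4.1.** *Let α be divergent. Let Γ ⊂ Diff(ℂ,0) be finitely generated, with α∘h ≈ α for all h ∈ Γ. Then Γ preserves a polar differential.*

For (M) this is essentially the theorem of Cerveau and Moussu [CMo]. We give a proof that covers both relations.

*Proof.* In case (M) we may replace α by a root, so that α is a coordinate and all αhα⁻¹ converge. Let Γ₁ be the subgroup of elements tangent to the identity. We first show that Γ₁ is cyclic.

Let h = z + azᵏ⁺¹ + ⋯ belong to Γ₁, with a ≠ 0. The functional equation relating α∘h to α has a holomorphic solution α_j asymptotic to α on each of the 2k petals of h. These petals contain sectors of any opening less than 2π/k. In case (M), α_j is obtained by composing Fatou coordinates of h and αhα⁻¹ [IY]. In case (A), put β = α∘h − α, and take $-\sum_{m\ge0}\beta\circ h^m$ on attracting petals and $\sum_{m\ge1}\beta\circ h^{-m}$ on repelling ones.

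On an overlap, consider the difference of consecutive solutions, read in a Fatou coordinate of αhα⁻¹ in case (M). It is a flat 1-periodic function of a Fatou coordinate T ∼ −1/(kazᵏ) of h. Looking at its first Fourier term, either α_{j+1} = α_j, or

$$\log|\alpha_{j+1}-\alpha_j|=\operatorname{Re}\frac{2\pi i\,m}{kaz^k}+o(|z|^{-k})\tag{3}$$

on a sector, for some nonzero integer m.

By (T4), α is k-summable with sums α_j. As α diverges, k is the same for all nontrivial h ∈ Γ₁. Hence h ↦ a embeds Γ₁ in ℂ. Also α has a singular direction, and the nonzero difference of its two lateral sums there does not depend on h. By (3), m/a does not depend on h. So all the numbers a are integer multiples of one number, and Γ₁ is cyclic.

If Γ₁ is generated by exp(v(z)∂_z) ≠ id, then Γ normalizes Γ₁. So it preserves the formal field v∂_z up to sign, and we take (dz/v)².

If Γ₁ is trivial, Γ embeds in ℂ\* through its multipliers. It is then finite, or it centralizes an element whose multiplier is not a root of unity. In both cases it is formally linearizable, and we take (dz/z)² in a linearizing coordinate. ∎

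For each component D, choose a transversal Σ_D at a point of D°, and let Hol_D be the holonomy group of 𝓕 on it. At an integrable singular point p ∈ D, let w_p = xᵃyᵇ be the local first integral. Transporting it along a fixed path in D° gives a nonconstant holomorphic function w_{p,D} on Σ_D. Its deck group is generated by the holonomy around p.

**Proposition 4.2.** *Fix one of the two relations. Suppose each Σ_D carries a divergent series θ_D such that:*

1. *θ_D∘h ≈ θ_D for all h ∈ Hol_D;*
2. *for each integrable corner p, there is a series Θ_p with θ_D ≈ Θ_p∘w_{p,D} for both components D through p.*

*Then 𝓕 is exceptional.*

*Proof.* Delete the non-integrable corners from the dual tree of E, and let T be one of the remaining subtrees.

*Step 1: a common cover.* There are nonconstant holomorphic germs ρ_D: (ℂ,0) → Σ_D, for D ∈ T, with

$$w_{p,D}\circ\rho_D=w_{p,D'}\circ\rho_{D'}\tag{4}$$

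at each corner p = D∩D′ of T. Indeed, add the vertices one at a time. The function w_{p,D′} is a power of a coordinate. So (4) can be solved for ρ_{D′} after precomposing all earlier maps with that power.

By condition 2 and (4), all θ_D∘ρ_D are equivalent to one divergent series α. Let Γ be generated by all germs h̃ with ρ_D∘h̃ = h∘ρ_D for some D ∈ T and h ∈ Hol_D. Each h has exactly deg ρ_D such lifts, so Γ is finitely generated. By condition 1, Lemma 4.1 applies and gives a Γ-invariant polar differential q.

The group Γ contains the deck group of each ρ_D. Hence q = ρ_D\*q_D for a Hol_D-invariant polar differential q_D. At each integrable p ∈ D it descends further, to q_D = w_{p,D}\*q_p. At a corner of T, both components give the same q_p, by (4).

*Step 2: solutions along D° and at integrable points.* Spread q_D along D° by holonomy and put R_D = (π\*ω)²/q_D. In a flow box, write π\*ω = G dy and q_D = (dy/y)²/r(y). Then R_D = G²y²r(y). So R_D is a section of $\hat{\mathcal O}$ over D°, and it solves (1) for π\*ω.

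At an integrable point, write π\*ω = G dw_p/w_p with G holomorphic, and q_p = (dw/w)²/r_p(w). Then G²r_p(w_p) lies in $\hat{\mathcal O}_p$ and extends R_D for each component D through p.

*Step 3: non-integrable singular points.* At such a point p, let Z be a local generating field with an isolated zero. By (T2), there is f ≠ 0 in ℂ[[x,y]] with Zf = (div Z)f.

Let {y = 0} be a branch of E, and write f = Σf_j(x)yʲ. The eigenvalue of Z along this branch is nonzero. So the f_j successively satisfy equations

$$xf_j'+u_j(x)f_j=v_j(x),$$

with u_j and v_j holomorphic on a fixed disc. Formal solutions of these regular singular equations converge on that disc. Thus f lies in $\hat{\mathcal O}_p$. Multiplying f² by the square of the holomorphic factor relating π\*ω to the form dual to Z, we get a solution $R_p\in\hat{\mathcal O}_p$ of (1).

On a transversal near p, the ratio R_D/R_p is a formal Laurent series invariant under the local holonomy. That holonomy has infinite order by (T2), whereas a nonconstant Laurent series has a finite stabilizer. So the ratio is a nonzero constant.

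*Step 4: gluing.* The subtrees T are joined in a tree pattern by the non-integrable corners. We can therefore multiply the solutions on the various T by constants so that they match at these corners. This gives a global section of $\hat{\mathcal O}$. By (T3) it is a formal series R ≠ 0 solving (1). ∎

**End of the proof of Theorem 3.1.** Suppose no θ_p converges. By §3, there are no dicritical components and no tangent saddle-nodes. Let θ_D be the series θ_p at the base point of Σ_D. It conjugates the holonomy of 𝓕 to that of 𝓖, which gives condition 1 for the relation (M).

At an integrable corner of 𝓕, the foliation 𝓖 is also integrable by (T2). Let w′_p be its first integral. The formal first integral w′_p∘Φ of 𝓕 has the form Θ_p(w_p). So w′_{p,D}∘θ_D = Θ_p∘w_{p,D}, which gives condition 2.

Hence 𝓕 is exceptional. Under (a), some θ_p therefore converges, and Proposition 3.4 applies. ∎

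## 5. Arbitrary dimension

We use coordinates (x,t) ∈ ℂ²×ℂⁿ⁻² on the source and (y,s) on the target. Write

$$\omega=\sum\alpha_i\,dx_i+\sum\beta_j\,dt_j,\qquad \omega'=\sum a_i\,dy_i+\sum b_j\,ds_j,\qquad \varphi=(Y,\Sigma).$$

The fields $\xi_{ij}=a_i\partial_{s_j}-b_j\partial_{y_i}$ are tangent to 𝓖.

### Sections

**Lemma 5.1** (cf. [MM]). *Every smooth curve γ through 0 with ω|_γ ≢ 0 lies in a section.*

*Proof.* Let γ be the x₁-axis, and consider the surfaces t = x₂P(x) with P a small affine map. In the space of 1-jets (x,t,p) of graphs, the equations α_i + Σβ_jp_{ji} = 0, for i = 1,2, define a set of codimension at least 2. This is clear where β ≠ 0, and the rest of the set lies above the singular set of 𝓕.

At each x with x₂ ≠ 0, the map from P to the 1-jet of the surface is a submersion. So for almost every P, the restricted form has at most countably many zeros off γ. On γ, the origin is an isolated zero. An analytic zero set with these properties is isolated at 0. ∎

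From now on S = {t = 0} is a section and ω₀ = ω|_S.

**Lemma 5.2.** *Every formal solution R₀ of (1) for ω₀ extends uniquely to a formal solution for ω. In particular, if 𝓕|_S is exceptional then so is 𝓕.*

*Proof.* For a field V tangent to 𝓕, write L_Vω = κ(V)ω and ∇_V = V − 2κ(V). Then [∇_V,∇_W] = ∇_{[V,W]}. By contraction, (1) says that ∇_VR = 0 for all tangent V.

Fix i ∈ {1,2} and put Λ_i = ℂ[[x]][1/α_i(x,0)]. Over Λ_i[[t]], the tangent fields have the commuting basis

$$V_0=\partial_{x_{3-i}}-\frac{\alpha_{3-i}}{\alpha_i}\partial_{x_i},\qquad V_j=\partial_{t_j}-\frac{\beta_j}{\alpha_i}\partial_{x_i}\quad(j\ge1).$$

By recursion on the degree in t, the commuting equations $\nabla_{V_j}R=0$, j ≥ 1, have a unique solution in Λ_i[[t]] with initial value R₀. The series $\nabla_{V_0}R$ solves the same equations with initial value 0, so it vanishes.

Uniqueness also holds with coefficients in the fraction field of ℂ[[x]]. So the solutions for i = 1 and i = 2 agree. Their coefficients lie in Λ₁∩Λ₂, which equals ℂ[[x]] because α₁(x,0) and α₂(x,0) are coprime. ∎

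### Extension from a section

**Theorem 5.3.** *A formal equivalence that converges on a section is approximable.*

*Proof.* After a holomorphic change of target coordinates, φ(x,0) = (x,0). The ideal J = (a₁(x,0),a₂(x,0)) contains 𝔪ᵉ for some e. We use Lemma 2.1 throughout.

*Step 1: reduction to a fibred map.* Write Σ = Q(Y,t), where Q is formal and Q(y,0) = 0. Slide along the ξ_{ij} for times τ_{ij}(x,t) that are homogeneous of degree k ≥ 1 in t. Since ∂_yQ ∈ (t), this changes Q_j by

$$\sum_i\tau_{ij}(y,t)\,a_i(y,0)\pmod{(t)^{k+1}}.$$

As 𝔪ᵉ ⊂ J, we can arrange, degree by degree in t, that Q is a polynomial in y of degree less than e.

Let 𝒱 be the finite-dimensional space of polynomial maps c: ℂ² → ℂⁿ⁻² of degree less than e. Define ι: ℂ²×𝒱 → ℂⁿ by ι(y,c) = (y,c(y)). Then

$$\varphi=\iota\circ\psi,\qquad \psi(x,t)=(Y(x,t),\hat c(t)),\qquad Y(x,0)=x,\quad \hat c(0)=0.$$

Put Ω = ι\*ω′ = A₁dy₁ + A₂dy₂ + ΣB_l dc_l. Then ψ\*Ω = uω, and it suffices to approximate the solution ψ. From now on we slide along $X=A_2\partial_{y_1}-A_1\partial_{y_2}$, which leaves ĉ unchanged.

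*Step 2: making the coefficients holomorphic.* Choose a small bidisc B such that ω and Ω are holomorphic near B×{0}, and both ω₀ and Ω|_{c=0} vanish in B only at 0. We arrange that all coefficients of $Y=\sum Y_\nu(x)t^\nu$ are holomorphic on B.

Suppose this holds for |ν| < k. The dx-part of ψ\*Ω = uω shows, by induction on |ν| < k, that u_νω₀ is holomorphic on B. Hence so is u_ν.

Now let |ν| = k and choose j with ν_j > 0. Take the coefficient of $t^\nu/t_j$ in the dt_j-part of ψ\*Ω = uω. It shows that

$$A_1(x,0)Y_{\nu,1}+A_2(x,0)Y_{\nu,2}$$

is holomorphic on B. By faithful flatness and Cartan's Theorem B, some Y′_ν ∈ 𝒪(B)² gives the same value. Since A₁(x,0) and A₂(x,0) are coprime, Y_ν − Y′_ν = g_ν X|_{c=0} with g_ν ∈ ℂ[[x]]. The slide for time $-\sum_{|\nu|=k}g_\nu t^\nu$ replaces each Y_ν by Y′_ν.

In the limit, Y ∈ 𝒪(B)[[t]]².

*Step 3: the obstruction.* Let x₀ ∈ B∖{0}, and let f₀ be a submersive first integral of ω₀ near x₀. It extends uniquely to a first integral f(x,t) of ω, and uniquely to a first integral g(y,c) of Ω.

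A *local matching* is a holomorphic germ y(x,t,c) at (x₀,0,0) with

$$y(x,0,0)=x,\qquad g(y(x,t,c),c)=f(x,t).$$

Here t and c are independent variables. The condition does not depend on f₀.

Near (x₀,0) there are coordinates (v,g,c) with X = ∂_v. So local matchings exist, and any two differ by a slide for a unique holomorphic time in the ideal (t,c).

Fix a small r, and let

$$K_1=\{|x_1|=r,\ |x_2|\le r\},\qquad K_2=\{|x_1|\le r,\ |x_2|=r\}.$$

Each K_i×{0} has a basis of Stein neighbourhoods. Since slides are additive, Theorem B of Cartan gives a matching $y^{(i)}$ near the whole of K_i×{0}. Near the torus K₁∩K₂ we have $y^{(1)}=\sigma*y^{(2)}$, with

$$\sigma(x,t,c)=\sum_{p,q\in\mathbb Z}\sigma_{pq}(t,c)\,x_1^px_2^q.$$

The σ_{pq} are holomorphic on a common neighbourhood of 0. Consider the system

$$\sigma_{pq}(t,c)=0\qquad(p<0,\ q<0).\tag{5}$$

*Step 4: ĉ solves (5).* Near each x₀, the series g(Y,ĉ) is a first integral of ω, formal in t, with initial value f₀. Such a first integral is determined recursively by its initial value, so it equals f. Consequently

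$$Y=\hat\tau_i*y^{(i)}(x,t,\hat c(t))$$

for a unique $\hat\tau_i\in\mathcal O(K_i)[[t]]$ vanishing at t = 0. On the torus,

$$\sigma(x,t,\hat c(t))=\hat\tau_2-\hat\tau_1.$$

The series τ̂₁ has no negative powers of x₂, and τ̂₂ has none of x₁. So c = ĉ(t) solves (5).

*Step 5: approximation.* Given L, (T1) gives a convergent solution c(t) of (5) with c ≡ ĉ mod (t)ᴸ. Splitting the Laurent series, we get

$$\sigma(x,t,c(t))=\tau_2-\tau_1,$$

with τ_i holomorphic near K_i×{0} and zero at t = 0. On the torus, τ̂₁ − τ₁ ≡ τ̂₂ − τ₂ mod (t)ᴸ. Adding these truncations to τ₁ and τ₂, we may assume τ_i ≡ τ̂_i mod (t)ᴸ.

The two maps $\tau_i*y^{(i)}(x,t,c(t))$ agree near the torus. They define a holomorphic map Y′ for t small and x near K₁∪K₂, which is the boundary of a bidisc. By Hartogs' theorem, Y′ extends over that bidisc. It satisfies Y′ ≡ Y mod (t)ᴸ.

Put ψ′ = (Y′,c(t)). Near the boundary, g∘ψ′ = f. So ψ′\*Ω∧ω = 0 there, and hence everywhere by analytic continuation. Thus ψ′\*Ω = u′ω, and restriction to t = 0 shows that u′ is a unit. So ψ′ is a convergent solution congruent to ψ mod (t)ᴸ. ∎

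### Proof of Theorem A

For n = 2, apply Theorem 3.1 and Lemma 2.1.

For n ≥ 3, choose a section S = {t = 0}. In case (a), take any section; 𝓕|_S is non-exceptional by Lemma 5.2. In case (b), take the given one. In case (c), take a section containing γ as its x₁-axis.

Let J ⊂ ℂ[[x]] be the ideal of coefficients of ω₀, with 𝔪ᵉ ⊂ J. Let 𝔞 be the ideal (x₂) in case (c), and 𝔪 otherwise. After a holomorphic change of target coordinates, φ ≡ id mod 𝔪²ᵉ⁺². In case (c) we can also arrange φ|_γ = id. The components of Σ(x,0) then lie in 𝔞𝔪²ᵉ.

We now move φ(S) into {s = 0}. Suppose that φ ≡ id mod 𝔪ᵉ⁺² and that the components of Σ(x,0) lie in $\mathfrak a\mathfrak m^\ell$, with ℓ ≥ 2e. By φ\*ω′ = uω and Nakayama's lemma, the two series a_i(φ(x,0)) generate J. So we can write

$$\Sigma_j(x,0)=-\sum_i\tau_{ij}(x)\,a_i(\varphi(x,0)),\qquad \tau_{ij}\in\mathfrak a\mathfrak m^{\ell-e}.$$

Slide successively along the ξ_{ij} for the times τ_{ij}. The new Σ(x,0) is of second order in these times, so its components lie in $\mathfrak a\mathfrak m^{\ell+1}$. The congruence φ ≡ id mod 𝔪ᵉ⁺² persists, and so does φ|_γ = id in case (c).

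In the limit, φ(x,0) = (φ₀(x),0). Here φ₀ is a formal equivalence from ω₀ to ω′|_{s=0}, and it satisfies (a), (b) or (c). By Theorem 3.1, a slide along $a_2\partial_{y_1}-a_1\partial_{y_2}$ makes φ converge on S. Theorem 5.3 and Lemma 2.1 finish the proof. ∎

## 6. Proof of Theorem B

Let φ conjugate Z to a holomorphic field X. By Theorem 3.1, φ is a slide along X of a convergent equivalence. Changing the source coordinates by that equivalence, we get φ = τ∗id and Z = vX, with v a convergent unit.

Since Dφ·X = (1 + Xτ)·X∘φ, the conjugacy equation reads v(1 + Xτ) = 1. So **Xτ converges**. We must show that τ converges.

Lift τ to a reduction M as in §3. It vanishes on E. In a flow box at a regular point p, the derivative ∂ₓτ converges. So τ is the sum of a convergent function and θ_p(y) := τ(0,y). The class of θ_p modulo convergent series is locally constant along each D°.

If one θ_p converges, convergence of τ spreads along regular points. It crosses singular points by the maximum principle, as in Lemma 3.3. Then τ converges by (T3). So it suffices to find one convergent θ_p.

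On a dicritical component, θ_p = 0.

At a tangent saddle-node, write the foliation as in Lemma 3.5 and put G = −(xᵏ∂ₓ + yb∂_y)τ/b₀. This series converges and vanishes on {y = 0}. Integrating along leaves and letting t → ∞ in each coefficient gives

$$\tau(x_0,y)=-\int_0^\infty G(x(s),P_s(y))\,ds.$$

The integral converges uniformly for small y, so τ(x₀,·) converges. This proves the theorem under (b).

Now assume (a) holds, (b) fails, and all θ_p diverge. Condition 1 of Proposition 4.2 holds for the relation (A), by local constancy. At an integrable corner with first integral w = xᵃyᵇ, the series (bx∂ₓ − ay∂_y)τ converges. This operator multiplies xⁱyʲ by the integer bi − aj. So τ is a convergent series plus a formal series Θ_p(w), which gives condition 2. The foliation is therefore exceptional, a contradiction. ∎

## 7. Proof of Theorem C

*Step 1: formal integrating factors have bounded order.* Under (a) there are none. Under (b), an integrating factor f has nonzero restriction to the section, by Lemma 5.2 applied to f².

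If there is a tangent saddle-node, f|_S is unique up to a constant, by (T2). If there is a dicritical component {x = 0}, write π\*ω₀ = G dy in a flow box. Then π\*(f|_S)/G depends only on y. So the order of f|_S along that component is fixed, and this bounds the order of f at 0.

*Step 2: symmetries close to the identity.* Let U_N be the group of formal self-equivalences congruent to the identity mod 𝔪ᴺ⁺¹, with N large. By [CL, §2], each Φ ∈ U_N equals exp ξ for a formal field ξ of order greater than N, and ω(ξ) is zero or an integrating factor. By Step 1, ω(ξ) = 0.

Let ξ₁,…,ξ_r generate the module of holomorphic tangent fields vanishing at 0. By flatness and the Artin–Rees lemma, ξ = Σg_iξ_i with formal g_i ∈ 𝔪, provided N is large. Put

$$W(\tau,z)=\mathrm{Fl}_{\xi_1}^{\tau_1}\circ\cdots\circ\mathrm{Fl}_{\xi_r}^{\tau_r}(z).$$

These flows preserve the module. Hence $\partial_{\tau_j}W=\sum_iC_{ij}(\tau,z)\,\xi_i(W)$ for a holomorphic matrix C, which we can choose with C(0,z) = I. Consider the equation

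$$\frac{d\tau}{ds}=C(\tau,z)^{-1}g(W(\tau,z)),\qquad \tau|_{s=0}=0.$$

Its right side lies in the ideal (z), so Picard iteration solves it in ℂ[s][[z]]. The solution satisfies W(τ(s,z),z) = exp(sξ)(z). Setting s = 1 gives

$$\Phi(z)=W(\tau(z),z),\qquad \tau(0)=0.\tag{6}$$

For convergent τ, the right side of (6) belongs to Fix. Truncating τ therefore gives $U_N\subset\widehat{\rm Fix}$. If Φ converges, (T1) gives a convergent solution τ of (6). So Iso ∩ U_N ⊂ Fix.

*Step 3: the isomorphism.* By Step 2, $\widehat{\rm Fix}=\mathrm{Fix}\cdot U_N$ and $\mathrm{Iso}\cap\widehat{\rm Fix}=\mathrm{Fix}$. By Theorem A, $\widehat{\rm Iso}=\mathrm{Iso}\cdot U_N$. Hence $\widehat{\rm Fix}$ is normal and the natural map is bijective.

*Step 4: finiteness under (a).* The l-jets of diffeomorphisms that preserve ω up to a unit mod 𝔪ˡ⁺¹ form a linear algebraic group. For fixed k, the images of these groups among k-jets stabilize to an algebraic group G_k. The maps G_{k+1} → G_k are surjective, and the inverse limit is $\widehat{\rm Iso}$.

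So each element of Lie(G_N) lifts to a formal field ξ with ξ(0) = 0 and L_ξω∧ω = 0. Again ω(ξ) is zero or an integrating factor, so it is zero by (a). By flatness, ξ is a limit of convergent tangent fields vanishing at 0. Their time-one maps belong to Fix.

The image of $\widehat{\rm Fix}$ in G_N thus contains the identity component. Since $\widehat{\rm Fix}$ also contains U_N, the quotient $\widehat{\rm Iso}/\widehat{\rm Fix}$ is a quotient of the finite group of components of G_N. ∎

## 8. The square root is necessary

Consider

$$\omega=x^2dy-(y^2-x)\,dx,\qquad \omega'=x^2dy-\bigl(y^2-x+\tfrac12xy\bigr)dx.$$

We show that ω is not rigid and has no formal integrating factor.

The equation x²y′ = y² − x has exactly two formal Puiseux solutions vanishing at 0. They are α(x) ± √x β(x), with α(0) = 0 and β(0) = 1. They diverge. Indeed, the substitution t = 1/x, y = u_t/u gives u_{tt} = u/t, whose formal solutions come from Hankel's divergent expansions of the Bessel functions of order 1.

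The formal change y = α + βY gives x²Y′ = β(Y² − x) + xY/2. This equation is defined by the closed form

$$\eta=\frac12\,d\log\frac{Y-\sqrt x}{Y+\sqrt x}-\beta(x)\,x^{-3/2}dx.$$

Write $\beta x^{-3/2}dx=d(-2x^{-1/2}\lambda(x))$, with λ(0) = 1. The change (x,Y) ↦ (x/λ², Y/λ) makes β = 1. So ω and ω′ are formally equivalent.

They are not analytically equivalent. The form ω′ has the two convergent separatrices x = 0 and y² = x, whereas ω has only x = 0.

Finally, if ω had a formal integrating factor f, the ratio of η to ω/f would be a first integral. It would be odd in √x, hence nonconstant. But after the substitution x = s², Y = sw, the foliation has a saddle-node at (s,w) = (0,1). This contradicts (T2).
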